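\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=\upshape(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bH}{\mathbf H}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfJ}{\mathsf J}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
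\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Cherenkov Friction for an Impurity in a BEC]{Cherenkov Friction for an Impurity\\ in a Bose--Einstein Condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We prove that a supersonic impurity is slowed down by a Bose--Einstein condensate, in the Bogoliubov--Fr\"ohlich model at small fixed coupling. Consider any state whose energy is at most that of a free impurity at twice the speed of sound. Then the asymptotic speed of the impurity does not exceed the speed of sound, and the time-averaged state, seen from the impurity, approaches the set of mixtures of polaron ground states. At any higher energy, the speed bound holds up to an error that vanishes with the coupling. The results concern the unitary dynamics as $t\to\infty$, with no infrared or ultraviolet cutoff.
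\end{abstract}

\maketitle

\section{Introduction}

Landau's picture of an impurity in a superfluid has two halves. An impurity that is slower than sound cannot create phonons and keeps its velocity. A faster one should emit Cherenkov radiation until it is no longer supersonic, and then travel on as a dressed particle, the Bose polaron. Both statements can be formulated in the Bogoliubov--Fr\"ohlich model, which arises from the many-body problem in suitable limits \cite{MS,LPS}. Hinrichs and Lampart \cite{HL} established the first half for this model, by proving that there is a ground state at every subsonic total momentum. They pointed out that the second half, which is seen in simulations \cite{See}, had no proof. In this article we prove it at weak coupling.

For a classical particle coupled to classical sound waves, deceleration to the speed of sound was shown by Fr\"ohlich and Gang \cite{FG} for a class of initial data. For a quantum particle, the slowdown is known in the kinetic limit \cite{Erd}, that is, on times of order $g^{-2}$ as the coupling $g$ tends to zero. The results at fixed coupling concern the instability of the bare mass shell. De Roeck, Fr\"ohlich and Pizzo \cite{DFP} excluded regular supersonic mass shells in a regularized massless Nelson model, outside a strip along the boundary of the energy--momentum spectrum. Duerinckx and Shirley \cite{DS} described the decay of the bare particle as a resonance, for massive bosons and for the friction model of \cite{DFS}, in which the waves do not propagate through space. For the Fr\"ohlich polaron, Schmidt \cite{Sch} recently proved that the ground state disappears at large momentum. These works do not determine how the particle moves after it has decayed. The long-time results for massless translation-invariant models in \cite{FGS,CFFS} hold below the threshold for Cherenkov emission.

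\subsection{The Bogoliubov--Fr\"ohlich Model}

We give the impurity mass one. Let $c>0$ be the speed of sound, $\xi>0$ half the inverse mass of the bosons, and $g>0$ the coupling constant. The phonons have the dispersion relation and form factor
\[
 \omega(k)=\sqrt{c^2|k|^2+\xi^2|k|^4},\qquad v(k)=g|k|\,\omega(k)^{-1/2}.
\]
Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$, annihilation operators $a_k$, field operators $\ph(f)=a(f)+a^*(f)$ and second quantization $\dG$. At total momentum $P$ and with ultraviolet cutoff $\Lambda<\infty$, the Hamiltonian is
\begin{equation}
 H_\Lambda(P)=\tfrac12p^2+\dG(\omega)+\ph(v\one_{|k|<\Lambda})-\Sigma_\Lambda,\qquad p=P-\dG(k).
\end{equation}
Here $p$ is the velocity of the impurity, and the constant $\Sigma_\Lambda$ is fixed by $\inf\spec H_\Lambda(0)=0$. This operator is selfadjoint on the domain of $\dG(k)^2+\dG(\omega)$. We need two known facts about it.

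\begin{prop}\label{prop:ren}
For all $P\in\R^3$ we have $H_\Lambda(P)\ge0$, and $H_\Lambda(P)$ converges in the norm resolvent sense to a selfadjoint operator $H(P)$ as $\Lambda\to\infty$.
\end{prop}
\begin{proof}
The inequality is due to Gross \cite{Gro}, see \cite[Lemma~3.4]{HL}. The convergence, with a $P$-independent energy subtraction, is due to Lampart \cite{Lam}, see \cite[Proposition~1.1]{HL}. It implies convergence of the infima of the spectra, so our choice of $\Sigma_\Lambda$ is admissible.
\end{proof}

We write $E(P)=\inf\spec H(P)$. The full Hamiltonian is $\bH=\int^\oplus H(P)\dd P$ on $L^2(\R^3;\cF)$, and the position of the impurity is $x=i\nabla_P$. In this representation the field is described in the frame of the impurity. A \emph{local observable} is an element of the $*$-algebra
\[
 \fA=\operatorname{span}\big\{e^{iy\cdot p}e^{i\ph(f)}:\ y\in\R^3,\ f\in C_c^\infty(\R^3\setminus\{0\})\big\}.
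\]
These observables test the velocity of the impurity and the field around it. We write $O(P)$ for the action of $O\in\fA$ at total momentum $P$.

\subsection{Friction}

It is convenient to label the polaron states by their velocity $w$.

\begin{prop}\label{prop:polaron}
Let $g$ be sufficiently small. For every $w\in\R^3$ with $|w|\le c$, there is a minimizer $P_w$ of $P\mapsto E(P)-w\cdot P$ such that $H(P_w)$ has a normalized ground state $\psi_w$. For $O\in\fA$, the expectation $\langle O\rangle_w=\ip{\psi_w}{O(P_w)\psi_w}$ is continuous in $w$.
\end{prop}
\begin{proof}
This is shown at the end of Section~\ref{sec:dress}.
\end{proof}

Since $E(P)-\frac12P^2$ is concave, $E$ is differentiable at $P_w$ with $\nabla E(P_w)=w$. We can now state the main result.

\begin{thm}\label{thm:main}
There is $g_0=g_0(c,\xi)>0$ such that the following holds for $0<g\le g_0$. Let $\Psi\in\Ran\one(\bH\le2c^2)$ be normalized and $\Psi_t=e^{-it\bH}\Psi$.
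\begin{enumerate}
\item For every $c'>c$,
\begin{equation}\label{eq:speed}
 \lim_{t\to\infty}\big\|\one(|x|\ge c't)\,\Psi_t\big\|=0 .
\end{equation}
\item As $\tau\to\infty$, every weak-$*$ limit point of the states $O\mapsto\frac1\tau\int_0^\tau\ip{\Psi_t}{O\Psi_t}\dd t$ on $\fA$ has the form $O\mapsto\int\langle O\rangle_w\dd\nu(w)$, with a probability measure $\nu$ on $\{|w|\le c\}$.
\item For every $P\in\R^3$, the operator $H(P)$ has no eigenvalue in $(E(P),2c^2]$.
\end{enumerate}
\end{thm}

For arbitrarily fast impurities we obtain the speed bound up to a small error.

\begin{thm}\label{thm:high}
For all $\cE_0>0$ and $c'>c$ there is $g_0>0$ such that \eqref{eq:speed} holds for all $0<g\le g_0$ and all $\Psi\in\Ran\one(\bH\le\cE_0)$.
\end{thm}

Both theorems are proved in Section~\ref{sec:dyn}.

\begin{rem}\label{rem:quench}
The energy $2c^2$ is that of a free impurity of speed $2c$, and all of the above conclusions fail for $g=0$. An impurity with momentum wave function $f$ injected into the condensate at rest is described by $f\otimes\Omega$. As $g\to0$, the energy distribution of this state converges to that of the free impurity (see the end of Section~\ref{sec:dyn}). So if $f$ is supported in $\{|P|<2c\}$, Theorem~\ref{thm:main} applies to all but a vanishing part of the state. For every $f\in L^2(\R^3)$ and $c'>c$, Theorem~\ref{thm:high} gives
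\[
 \lim_{g\downarrow0}\ \limsup_{t\to\infty}\big\|\one(|x|\ge c't)e^{-it\bH}(f\otimes\Omega)\big\|=0 .
\]
\end{rem}

\begin{rem}
We expect Theorem~\ref{thm:main} to hold at all energies, but do not prove this. The restriction enters only in Proposition~\ref{prop:exact}. At higher energy, a barely supersonic impurity that is accompanied by many collinear phonons could have enough energy to turn and follow its own radiation. We also obtain no rate of convergence, and we do not show that the limit point in (ii) is unique.
\end{rem}

The golden rule rate of Cherenkov emission vanishes at the speed of sound. No perturbative argument on a fixed time scale can therefore give Theorem~\ref{thm:main}. Instead of following the evolution, we classify approximate eigenvectors of $H(P)$, which control all long-time averages. Among those of maximal velocity we choose one of minimal energy, in the spirit of Kenig and Merle \cite{KM}. It loses no phonons to infinity or to zero momentum, and hence obeys virial identities.

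Dilation of the phonon momenta then shows that a subsonic state of this kind is a ground state, and bounds the energy of a supersonic one by its excess speed. Transverse dilation, combined with a golden rule test vector, shows that the excess speed is small. We adapt these two devices from \cite{DFP}. There remains the strip along the boundary of the spectrum, the analogue of the region left open in that work. Here the energy bound implies that soft Cherenkov phonons move sideways faster than the impurity can, which limits their number. This contradicts the singularity of the pull-through formula on the Cherenkov cone. A similar singularity rules out supersonic travelling waves of the Gross--Pitaevskii equation \cite{Gra}.

The estimates must be accurate arbitrarily close to the sonic threshold. For this we dress the impurity scale by scale, following Pizzo \cite{Piz}, and gain a power of the scale from its recoil. This is the subject of Section~\ref{sec:dress}. The extremal states are constructed in Section~\ref{sec:weyl} and classified in Section~\ref{sec:rigid}. Section~\ref{sec:dyn} returns to the dynamics.

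\section{The Dressed Impurity and Its Ground States}\label{sec:dress}

From now on we fix an energy $\cE>0$ and set $\sigma_*=2\cE+c^2+2$ and $\lambda_*=2000\sigma_*$. The coupling $g>0$ is sufficiently small. Unless stated otherwise, the threshold for $g$ and the positive constants $C$ and $\kappa$ depend only on $c,\xi,\cE$. We work at a large finite cutoff $\Lambda$, and no constant depends on it.

Fix $w$ with $|w|\le c$. By rotation invariance we may take $w=|w|e_1$. Let $\omega_w(k)=\omega(k)-w\cdot k$ and
\begin{equation}
 K(P)=H_\Lambda(P)-w\cdot P+\tfrac12w^2=\tfrac12(p-w)^2+\dG(\omega_w)+\ph(v\one_{|k|<\Lambda})-\Sigma_\Lambda .
\end{equation}
We put $m=m(\Lambda)=\inf_P\inf\spec K(P)$.

Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$. The \emph{soft} momenta at scale $\lambda>0$ are
\[
 S_\lambda=\{k:s(k)\le\lambda\},\qquad s(k)=\omega(k)-c|k|+\tfrac c2\vartheta(|k|)(|k|-k_1)\le\omega_w(k).
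\]
For large $\lambda$ the set $S_\lambda$ is a ball. On $S_{2\lambda_*}$ we have $|k|^3+(|k|-k_1)\le Cs(k)$. In particular, there is $C_1$ such that for $\lambda\le\lambda_*$
\begin{equation}\label{eq:recoil}
 k\in S_{2\lambda},\quad |k|\ge C_1\sqrt\lambda,\quad |Y|\le\sqrt\lambda\qquad\Longrightarrow\qquad Y_1-k_1\le-\tfrac12|k| .
\end{equation}
In the variables $r=|k|$ and $t=|k|-k_1$ the volume element is $2\pi r\dd r\dd t$. As $v^2\le Cg^2\min\{r,1\}$, we find for $\lambda\le2\lambda_*$ and $\rho>0$
\begin{equation}\label{eq:int}
 \int_{S_\lambda\cap\{|k|\le\rho\}}v^2\le Cg^2\lambda\rho^3,\qquad
 \int_{S_\lambda\cap\{|k|\le\rho\}}\frac{v^2}{\omega_w}\le Cg^2\rho^{8/3},\qquad
 \int_{S_\lambda}\frac{v^2}{|k|^2}\le Cg^2\lambda^{4/3}.
\end{equation}
For all $\lambda>0$ we have $\int_{S_\lambda}v^2\le Cg^2\lambda^2$ and $\int_{S_\lambda}v^2/\omega_w\le Cg^2\min\{\lambda,\sqrt\lambda\}$. If $S\subset S_\lambda$ and $T_S=\dG(\omega_w\one_S)$, the usual bounds on creation and annihilation operators therefore give
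\begin{equation}\label{eq:field}
 \pm\ph(v\one_S)\le gT_S+Cg\lambda,\qquad \|\ph(v\one_S)\psi\|\le Cg\sqrt\lambda\,\|(T_S+\lambda)^{1/2}\psi\| .
\end{equation}

Let $\cF_\lambda\subset\cF$ be the subspace without phonons in $S_\lambda$, and let $h_\lambda(Q)$ be the compression of $K(Q)$ to $\cF_\lambda$. Put $e_\lambda(Q)=\inf\spec h_\lambda(Q)$ and $m_\lambda=\inf_Qe_\lambda(Q)\ge m$. We have
\begin{equation}\label{eq:shift}
 h_\lambda(Q+q)=h_\lambda(Q)+q\cdot\nabla h_\lambda(Q)+\tfrac12q^2\ge m_\lambda,
\end{equation}
and hence, for all $\mu>0$,
\begin{equation}\label{eq:gradh}
 \pm\partial_jh_\lambda(Q)\le\mu^{-1/2}\big(h_\lambda(Q)-m_\lambda+\mu\big).
\end{equation}

\begin{lem}\label{lem:scales}
For every $\lambda>0$, the function $e_\lambda$ has a unique minimizer $Q_\lambda$. With $Y=Q-Q_\lambda$ and $\cB_\lambda=\{Q:|Y|\le\sqrt\lambda/4\}$, the following holds.
\begin{enumerate}
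\item For $Q\in\cB_\lambda$, $e_\lambda(Q)$ is a simple eigenvalue of $h_\lambda(Q)$, and the rest of the spectrum lies in $[m_\lambda+\lambda/2,\infty)$. Moreover $\|\nabla^2e_\lambda(Q)-1\|\le Cg^{2/3}$, and the eigenprojection satisfies $\|\nabla\pi_\lambda(Q)\|\le C\lambda^{-1/2}$.
\item For all $Q$ we have $e_\lambda(Q)-m_\lambda\ge\frac13\min\{Y^2,\lambda/16\}$. If $Y_1\le0$, then also $e_\lambda(Q)-m_\lambda\ge\kappa\min\{Y_1^2,1\}$.
\item We have $|Q_\lambda-w|\le C\sqrt g$ and $m\ge-C\sqrt g$. There is a normalized ground state $\psi^\lambda$ of $h_\lambda(Q_\lambda)$ with $\|\psi^\lambda-\Omega\|\le Cg$.
\end{enumerate}
\end{lem}

\begin{proof}
If $S_\lambda\supset\{|k|<\Lambda\}$, then $h_\lambda$ contains no interaction and (i), (ii) hold with $Q_\lambda=w$. We deduce (i), (ii) at scale $\lambda$ from their validity at the scales $\mu=2\lambda,4\lambda,\dots$. Of the inductive bound on the Hessian, the estimates below use only that it is at most $1/100$, so their constants do not grow along the induction.

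\emph{Step 1: the gap.} Let $P'$, $T'$ and $\ph'$ be the parts of $\dG(k)$, $\dG(\omega_w)$ and the interaction that belong to $S_\mu\setminus S_\lambda$. Then $h_\lambda(Q)=h^0(Q)+\ph'$ with $h^0(Q)=h_\mu(Q-P')+T'$. The operator $h^0(Q)$ equals $h_\mu(Q)$ on $\cF_\mu$, and is at least $m_\mu+\lambda$ on the complement. We have $e_\lambda\le e_\mu$, and \eqref{eq:field} gives $h_\lambda-m_\mu\ge(1-g)(h^0-m_\mu)-Cg\lambda$. In particular,
\[
 e_\lambda(Q)-m_\mu\ge(1-g)\min\{e_\mu(Q)-m_\mu,\lambda\}-Cg\lambda .
\]
Hence $0\le m_\mu-m_\lambda\le Cg\lambda$, and $e_\lambda$ has a minimizer $Q_\lambda$ with
\begin{equation}\label{eq:Qstep}
 |Q_\lambda-Q_\mu|\le C\sqrt{g\lambda}.
\end{equation}
Outside $\cB_\lambda$ we have $e_\mu-m_\mu\ge\lambda/40$, and so $e_\lambda-m_\lambda\ge\lambda/48$. On the larger ball $\cB_\mu$ we have $e_\mu-m_\mu\le\lambda/8$ and $e_\lambda-m_\lambda\le\lambda/4$, while the second min-max value of $h_\lambda$ is at least $m_\lambda+\lambda/2$. By \eqref{eq:shift}, \eqref{eq:gradh} and analytic perturbation theory, $e_\lambda$ and $\pi_\lambda$ extend to a complex ball of radius $\kappa\sqrt\lambda$ around each point of $\cB_\mu$, with $|e_\lambda-m_\lambda|\le\lambda$ and $\|\pi_\lambda\|\le C$. The same applies to $e_\mu$. Cauchy's estimates give
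\begin{equation}\label{eq:third}
 |\nabla^3e_\lambda|+|\nabla^3e_\mu|+\|\nabla\pi_\lambda\|\le C\lambda^{-1/2}\qquad\text{on }\cB_\mu .
\end{equation}

\emph{Step 2: the energy increment.} Let $Q\in\cB_\mu$ and let $\psi^0$ be the normalized ground state of $h^0(Q)$. On its orthogonal complement $\pm\ph'\le\frac12(h^0(Q)-e_\mu(Q))$, and $\ip{\psi^0}{\ph'\psi^0}=0$. Completing the square yields
\[
 e_\mu(Q)-e_\lambda(Q)\le2\big\|(h^0(Q)-e_\mu(Q))^{-1/2}\ph'\psi^0\big\|^2
 \le2\int_{S_\mu\setminus S_\lambda}\frac{v(k)^2\dd k}{e_\mu(Q-k)+\omega_w(k)-e_\mu(Q)} .
\]
The denominator is at least $\frac78\omega_w(k)\ge\frac78\lambda$. If $\lambda\le1$, it is also at least $\kappa|k|^2$, by \eqref{eq:recoil} and the second bound in (ii) at scale $\mu$. Thus
\begin{equation}\label{eq:incr}
 0\le e_\mu-e_\lambda\le C\lambda\eps_\lambda\quad\text{on }\cB_\mu,\qquad \eps_\lambda=g^2\min\{\lambda^{1/3},\lambda^{-1/2}\}.
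\end{equation}

\emph{Step 3: the Hessian.} We compare second derivatives of $e_\mu-e_\lambda$ with second differences of step $\eps_\lambda^{1/3}\sqrt\lambda$. By \eqref{eq:third} and \eqref{eq:incr}, this gives $\|\nabla^2e_\lambda-\nabla^2e_\mu\|\le C\eps_\lambda^{1/3}$ on $\cB_\lambda$. The sum of these errors over all dyadic scales is at most $Cg^{2/3}$. This proves (i), the first bound in (ii), and uniqueness of $Q_\lambda$.

\emph{Step 4: the second bound in \textup{(ii)}.} It follows from the first one unless $\lambda<1$ and $Y_1<-3\sqrt\lambda$. In that case let $\nu$ be the largest number $2^j\lambda\le\min\{Y_1^2/9,1\}$, and let $P',T'$ now refer to $S_\nu\setminus S_\lambda$. Then
\[
 h_\lambda(Q)\ge h_\nu(Q-P')+\tfrac12T'-Cg\nu .
\]
We have $|Q_\nu-Q_\lambda|\le\sqrt\nu$ by \eqref{eq:Qstep}, and $-P_1'\le T'/c$. So for each configuration of phonons, $T'\ge c\sqrt\nu$ or $|Q-P'-Q_\nu|\ge\sqrt\nu$. In both cases the right side is at least $m_\nu+\kappa\nu\ge m_\lambda+\kappa\nu$, with $\kappa$ depending only on $c$. This closes the induction.

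\emph{Step 5: proof of \textup{(iii)}.} Fix $\lambda_1\ge(16c)^2$ such that $S_\lambda$ is a ball for $\lambda\ge\lambda_1$. For these $\lambda$, the function $e_\lambda(Q)+w\cdot Q$ is radial. If $|Q_{2\lambda}|\le2c$, then $0\in\cB_\lambda$ by \eqref{eq:Qstep}, so $\nabla e_\lambda(0)=-w$ and (i) gives $|Q_\lambda-w|\le Cg^{2/3}$. By induction this holds for all $\lambda\ge\lambda_1$. The smaller scales add at most $C\sqrt g$, by \eqref{eq:Qstep}. Since $e_{\lambda_1}(0)\ge\frac12w^2$, (i) also gives $m_{\lambda_1}\ge-Cg^{2/3}$, and $m\ge m_{\lambda_1}-Cg$ by \eqref{eq:field}.

Finally, (i) and (ii) imply
\begin{equation}\label{eq:proj}
 1-\pi_\lambda(Q_\lambda)\le C\lambda^{-1}\big(h_\lambda(Q)-m_\lambda\big)\qquad\text{for all }Q .
\end{equation}
Take $Q=Q_{2\lambda}$ and the expectation in $\psi^{2\lambda}$. By \eqref{eq:incr}, $m_{2\lambda}-m_\lambda\le C\lambda\eps_\lambda$, so $\|\psi^\lambda-\psi^{2\lambda}\|\le C\eps_\lambda^{1/2}$ for a suitable phase. Summing over the scales finishes the proof.
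\end{proof}

Now fix $P$ and $\lambda\le\lambda_*$. We regard a vector $\psi\in\cF$ as a function of the configuration of phonons in $S_\lambda$, with values in $\cF_\lambda$. Its pointwise norm $|\psi|$ is an element of the Fock space over $L^2(S_\lambda)$. In this picture
\[
 P_S=\dG(k\one_{S_\lambda}),\qquad T=\dG(\omega_w\one_{S_\lambda}),\qquad Y=P-P_S-Q_\lambda
\]
are multiplication operators. We abbreviate
\[
 \sfh(Y)=h_\lambda(Q_\lambda+Y)-m_\lambda,\qquad \sfe(Y)=e_\lambda(Q_\lambda+Y)-m_\lambda,\qquad \pi(Y)=\pi_\lambda(Q_\lambda+Y).
\]
Then $p-w=\nabla\sfh(Y)$ and
\begin{equation}\label{eq:split}
 K(P)=m_\lambda+K_0+\ph_S,\qquad K_0=\sfh(Y)+T,\qquad\ph_S=\ph(v\one_{S_\lambda}).
\end{equation}
We use the norm $\|\psi\|_*=\|(K_0+\lambda^{4/3})^{1/2}\psi\|$. The next lemma uses the recoil of the impurity to improve the power of $\lambda$ in \eqref{eq:field}.

\begin{lem}\label{lem:form}
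We have $\ip{|\chi|}{a(v\one_{S_\lambda})|\psi|}\le Cg\|\chi\|_*\|\psi\|_*$. Consequently,
\begin{equation}\label{eq:compare}
 0\le m_\lambda-m\le Cg\lambda^{4/3},\qquad \pm\big(K(P)-m-K_0\big)\le Cg\big(K_0+\lambda^{4/3}\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:int}, the momenta $|k|\le C_1\sqrt\lambda$ contribute at most $Cg\lambda^{2/3}\|\chi\|\|T^{1/2}\psi\|$. The part of $\chi$ with $|Y|>\sqrt\lambda$ has norm at most $C\lambda^{-1/2}\|\chi\|_*$ by Lemma~\ref{lem:scales}(ii), while $\|a(v\one_{S_\lambda})|\psi|\|\le Cg\sqrt\lambda\|\psi\|_*$. Both terms obey the claimed bound.

Now let $\chi$ be supported in $|Y|\le\sqrt\lambda$. Let $v_\rho$ be the restriction of $v\one_{S_\lambda}$ to $\rho<|k|\le2\rho$, where $C_1\sqrt\lambda\le\rho\le C\lambda^{1/3}$. Creating a phonon replaces $Y$ by $Y-k$, so $a^*(v_\rho)|\chi|$ is supported in $Y_1\le-\rho/2$ by \eqref{eq:recoil}. There $\sfh\ge\kappa\rho^2$. With \eqref{eq:int} we obtain
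\[
 \ip{a^*(v_\rho)|\chi|}{|\psi|}\le Cg\big((\lambda\rho^3)^{1/2}\|\chi\|+\rho^{4/3}\|T^{1/2}\chi\|\big)\frac{\|\psi\|_*}\rho
 \le Cg\big((\rho\lambda^{-1/3})^{1/2}+\rho^{1/3}\big)\|\chi\|_*\|\psi\|_* .
\]
Summing over dyadic $\rho$ proves the first claim. It gives $\pm\ph_S\le Cg(K_0+\lambda^{4/3})$, and \eqref{eq:compare} follows from \eqref{eq:split}.
\end{proof}

We prove Proposition~\ref{prop:polaron} together with the following local uniqueness statement.

\begin{lem}\label{lem:unique}
As $\Lambda\to\infty$, $m(\Lambda)$ converges to $m(\infty)=\inf_P(E(P)-w\cdot P+\frac12w^2)$. Suppose $\Lambda_n\to\infty$, $\|\phi_n\|=1$ and $\ip{\phi_n}{K(P_n)\phi_n}\to m(\infty)$, where $K$ has the cutoff $\Lambda_n$. Then $\ip{\phi_n}{O(P_n)\phi_n}\to\langle O\rangle_w$ for all $O\in\fA$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:polaron} and Lemma~\ref{lem:unique}]
Proposition~\ref{prop:ren} gives $\limsup m(\Lambda)\le m(\infty)$. Take $\lambda=1/\Lambda$. By Lemma~\ref{lem:scales}(iii), every sequence of cutoffs tending to infinity has a subsequence along which $Q_\lambda$ converges to some $P_w$ and $\psi^\lambda$ converges weakly to a nonzero vector. By \eqref{eq:shift}, \eqref{eq:gradh} and \eqref{eq:compare}, $\ip{\psi^\lambda}{K(P_w)\psi^\lambda}=m(\Lambda)+o(1)$. Hence $m(\Lambda)\to m(\infty)$ and $P_w$ is a minimizer. Moreover, $(H_\Lambda(P_w)+1)^{-1}\psi^\lambda-(E(P_w)+1)^{-1}\psi^\lambda\to0$. The weak limit is therefore a ground state of $H(P_w)$. We fix one such $P_w$ and call the normalized limit $\psi_w$.

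Let $O=e^{iy\cdot p}e^{i\ph(f)}$, and let $\lambda\le1$ be so small that $f$ vanishes on $S_\lambda$. Then $O(P)=e^{iy\cdot Y}O(Q_\lambda)$, with $O(Q_\lambda)$ acting on $\cF_\lambda$. Suppose $\|\phi\|=1$ and $\ip\phi{(K(P)-m)\phi}\le\lambda^{4/3}$. Then $\ip\phi{\sfh\phi}\le C\lambda^{4/3}$ by \eqref{eq:compare}. Lemma~\ref{lem:scales}(ii) and \eqref{eq:proj} give
\[
 \big|\ip\phi{O(P)\phi}-\ip{\psi^\lambda}{O(Q_\lambda)\psi^\lambda}\big|\le C(1+|y|)\lambda^{1/6}.
\]
For large $n$ this applies to $\phi_n$. It also applies, after normalization, to
\begin{equation}\label{eq:approx}
 \psi_n=(E(P_w)+1)(H_{\Lambda_n}(P_w)+1)^{-1}\psi_w,
\end{equation}
since $\psi_n\to\psi_w$ and $(H_{\Lambda_n}(P_w)-E(P_w))\psi_n\to0$. Letting $n\to\infty$ and then $\lambda\to0$ proves the lemma.

If $w_j\to w$, then $P_{w_j}$ is a minimizing sequence for $E(P)-w\cdot P$, because it is bounded. The lemma, applied to the approximations \eqref{eq:approx} of $\psi_{w_j}$ with sufficiently large cutoffs, gives $\langle O\rangle_{w_j}\to\langle O\rangle_w$.
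\end{proof}

\section{Extremal Weyl Sequences}\label{sec:weyl}

In this section we construct approximate eigenvectors that satisfy virial identities. Constants may here depend on bounds for $|P|$ and on the sets and test functions involved. Let $\|\phi\|_\pm=\|(H_\Lambda(P)+1)^{\pm1/2}\phi\|$. From
\begin{equation}\label{eq:Hshift}
 H_\Lambda(P+q)=H_\Lambda(P)+q\cdot p+\tfrac12q^2\ge0
\end{equation}
we get $\|p_j\phi\|_-\le\|\phi\|_+$. It also shows that these norms change by a bounded factor under bounded changes of $P$. Writing $m_c$ for the value of $m$ at $|w|=c$, we have
\begin{equation}\label{eq:cone}
 H_\Lambda(P)\ge c|P|-\tfrac12c^2+m_c,\qquad m_c\ge-C\sqrt g .
\end{equation}

\begin{lem}\label{lem:number}
Let $H=H_\Lambda(P)$ and let $B\subset\R^3$ be bounded. Then $\|\dG(\omega\one_B)^j\phi\|\le C\|(H+1)^j\phi\|$ for $j=\frac12,1$. If $B$ is compact, $0\notin B$, and $b=\one_Bb\one_B$ is a bounded operator on $L^2(\R^3)$, then
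\[
 \int_B\|a_k\phi\|_+^2\dd k\le C\|(H+1)\phi\|^2,\qquad \|\dG(b)\phi\|_+\le C\|b\|\,\|(H+1)^{3/2}\phi\| .
\]
\end{lem}

\begin{proof}
Write $\sfN=H+1-\ph(v\one_B)=H^B+\dG(\omega\one_B)+1$. For a fixed configuration of phonons in $B$ with total momentum $q$, the operator $H^B$ is a compression of $H_\Lambda(P-q)$. Hence $H^B\ge0$ and $\|\ph(v\one_B)\phi\|\le C\|\sfN^{1/2}\phi\|$. So $\sfN$ and $H+1$ have equivalent form norms and equivalent graph norms, which proves the first claim.

In the second case $\dG(\one_B)\le C\sfN$. By \eqref{eq:Hshift}, adding, removing or moving one phonon in $B$ changes the form $\sfN$ by at most a bounded factor. Working in each sector of $\dG(\one_B)$, we obtain
\[
 \|\ph(v\one_B)\phi\|_+^2+\int_B\|a_k\phi\|_+^2\dd k\le C\|\sfN\phi\|^2,\qquad\|\dG(b)\phi\|_+\le C\|b\|\|\sfN^{3/2}\phi\| .
\]
The first of these bounds also gives $\|\sfN^{3/2}\phi\|\le C\|\sfN\phi\|_+\le C\|(H+1)^{3/2}\phi\|$.
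\end{proof}

For such $b$, the commutation relations give the form identity
\begin{equation}\label{eq:comm}
 [H,\dG(b)]=\dG\Big([\omega,b]-\tfrac12\sum_j[k_j,[k_j,b]]\Big)-\sum_jp_j\,\dG([k_j,b])+a(b^*v)-a^*(bv).
\end{equation}

A \emph{Weyl sequence} at $(P,E)$ consists of cutoffs $\Lambda_n\to\infty$ and a bounded sequence $\phi_n\in\cF$ such that
\[
 \|r_n\|_-\to0,\qquad r_n=(H_{\Lambda_n}(P)-E)\phi_n .
\]
It is then bounded in $\|\cdot\|_+$. Projecting onto slowly shrinking spectral intervals around $E$ changes $\phi_n$ by $o(1)$ in this norm. We always assume this has been done, so that $\|(H_{\Lambda_n}(P)+1)^jr_n\|\to0$ for all $j$. When two Weyl sequences occur together, they have the same $P$, $E$ and $\Lambda_n$. For almost every $|k|<\Lambda_n$ we have the pull-through formula
\begin{equation}\label{eq:pull}
 L_ka_k\phi_n=a_kr_n-v(k)\phi_n,\qquad L_k=H_{\Lambda_n}(P-k)+\omega(k)-E .
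\end{equation}
Note that $a_kp=(p-k)a_k$, and that $p-k$ is the velocity at total momentum $P-k$.

Let $A$ be either $p_1$ or a selfadjoint element of $\fA$. Consider the set of all pairs $(E,\lim\ip{\phi_n}{A\phi_n})$ arising from normalized Weyl sequences with $E\le\cE$ and any $P$. It is nonempty by Proposition~\ref{prop:polaron} with $w=0$. By \eqref{eq:cone} only bounded $P$ occur, so the set is compact by \eqref{eq:Hshift} and a diagonal argument. Let $\alpha=\alpha(A)$ be the maximum of the second coordinate, and let $E_*$ be the least energy at which it is attained. A normalized Weyl sequence realizing $(E_*,\alpha)$ is called \emph{extremal}.

\begin{lem}\label{lem:ineq}
For every $\eps>0$ there is $M$ such that for all $\Lambda\ge M$, $P\in\R^3$, $E\le\cE$ and all $\phi$ in the form domain,
\begin{equation}\label{eq:ineq}
 \ip\phi{(A(P)-\alpha)\phi}\le\eps\|\phi\|^2+M\|(H_\Lambda(P)-E)\phi\|_-^2 .
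\end{equation}
For every $\beta>0$, there are $\eps<0$ and $M$ for which the same holds for all $E\le E_*-\beta$.
\end{lem}

\begin{proof}
Otherwise there are normalized $\phi_n$ and $P_n,E_n,\Lambda_n$ that violate \eqref{eq:ineq} with $M=n$. For $E\le\cE$, the left side is at most $C\|\phi\|^2+C\|(H_\Lambda(P)-E)\phi\|_-^2$, uniformly in $P$. Hence $\|(H_{\Lambda_n}(P_n)-E_n)\phi_n\|_-\to0$. By \eqref{eq:cone}, $(P_n,E_n)$ is bounded. A subsequence is then a Weyl sequence with $\lim\ip{\phi_n}{A\phi_n}\ge\alpha+\eps$. This is impossible for $\eps>0$. By compactness, it is also impossible for $E\le E_*-\beta$ and $\eps<0$ close to zero.
\end{proof}

Let $\phi_n$ be extremal and let $\chi_n$ be another Weyl sequence. Applying \eqref{eq:ineq} to $\phi_n+z\chi_n$ with small complex $z$ gives
\begin{equation}\label{eq:euler}
 \ip{\chi_n}{(A-\alpha)\phi_n}\to0 .
\end{equation}

Let $\Delta_qf(k)=f(k+q)-f(k)$. We call a Weyl sequence \emph{tight} if, for all $\zeta\in C_c^\infty(\R^3\setminus\{0\})$,
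\begin{equation}\label{eq:tight}
 \lim_{\rho\to0}\limsup_n\int_{|k|<\rho}\omega(k)\|a_k\phi_n\|^2\dd k=0,\qquad
 \lim_{q\to0}\limsup_n\int\|\Delta_q(\zeta(k)a_k\phi_n)\|^2\dd k=0 .
\end{equation}
For any Weyl sequence, \eqref{eq:pull} and Lemma~\ref{lem:number} show that $\Theta(k)=\Delta_q(\zeta(k)a_k\phi_n)$ satisfies
\begin{equation}\label{eq:Theta}
 \int\|L_k\Theta(k)\|_-^2\dd k\le C|q|^2+o(1),
\end{equation}
uniformly for small $q$. For a tight sequence, the second limit in \eqref{eq:tight} therefore also holds with $\|\cdot\|_+$.

\begin{prop}\label{prop:tight}
Extremal Weyl sequences are tight.
\end{prop}

\begin{proof}
If either condition failed, we could remove phonons and lower the energy without changing the expectation of $A$. We pass to subsequences without comment.

Suppose the first condition fails. Then there are $\beta>0$ and balls $B_n$ shrinking to the origin such that $T_n=\dG(\omega\one_{B_n})$ has expectation at least $2\beta$. Since $\|T_n\phi_n\|\le C$, we get $\|\one(T_n\ge\beta)\phi_n\|\ge\beta/C$. View $\phi_n$ as a function of the configuration $\mathbf k$ of phonons in $B_n$, with total momentum $q(\mathbf k)$. Its values $\phi_n(\mathbf k)$ are vectors in $\cF$ with no phonons in $B_n$. As $\|v\one_{B_n}\|\to0$ and $\ph(v\one_{B_n})\phi_n\to0$, we have
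\[
 \int\big\|\big(H_{\Lambda_n}(P-q(\mathbf k))-E_*+T_n(\mathbf k)\big)\phi_n(\mathbf k)\big\|^2\dd\mathbf k\to0 .
\]
For large $n$, the operator $A(P)$ acts on $\phi_n(\mathbf k)$ as $A(P-q(\mathbf k))$. We apply the second part of Lemma~\ref{lem:ineq} where $T_n(\mathbf k)\ge\beta$, and the first part with arbitrarily small $\eps$ elsewhere. This gives $\lim\ip{\phi_n}{A\phi_n}<\alpha$, a contradiction.

For the second condition, let $q_n\to0$. Let $b_n$ be the operator $f\mapsto\Delta_{q_n}(\zeta f)$, and let $\Theta_n(k)=\Delta_{q_n}(\zeta(k)a_k\phi_n)$. The commutators of $b_n^*b_n$ with $\omega$ and $k$ are $O(|q_n|)$, and $b_nv\to0$. By \eqref{eq:comm} and Lemma~\ref{lem:number}, $\chi_n=\dG(b_n^*b_n)\phi_n$ is a Weyl sequence. We commute $a_k$ through $A$, using $a_kp=(p-k)a_k$ and $a_ke^{i\ph(f)}=e^{i\ph(f)}(a_k+if(k))$. The result is
\[
 \ip{\chi_n}{(A-\alpha)\phi_n}=\int\ip{\Theta_n(k)}{(A(P-k)-\alpha)\Theta_n(k)}\dd k+O(|q_n|).
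\]
The left side tends to zero by \eqref{eq:euler}. On the support of $\Theta_n$ we have $E_*-\omega(k)\le E_*-\beta$ for some $\beta>0$. By Lemma~\ref{lem:ineq} and \eqref{eq:Theta}, the right side is at most $\eps\int\|\Theta_n\|^2+o(1)$ with $\eps<0$. Hence $\int\|\Theta_n\|^2\to0$.
\end{proof}

\begin{lem}\label{lem:virial}
Let $\phi_n$ be a tight Weyl sequence. Let $X$ be a compactly supported Lipschitz vector field on $\R^3$, smooth away from the origin, with $X(0)=0$. With $v_X=X\cdot\nabla v+\frac12v\dv X$, we have
\begin{equation}\label{eq:virial}
 \int X(k)\cdot\big\langle a_k\phi_n,\big(\nabla\omega(k)-(p-k)\big)a_k\phi_n\big\rangle\dd k+\ip{\phi_n}{\ph(v_X)\phi_n}\to0 .
\end{equation}
\end{lem}

\begin{proof}
First let $X$ vanish near the origin, and set $b_t=t^{-1}\sum_jX_j\Delta_{te_j}$. For fixed small $t$, the expectation of \eqref{eq:comm} with $b=b_t$ tends to zero as $n\to\infty$. We have
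\[
 [k_j,b_t]=-X_j(1+\Delta_{te_j}),\qquad [\omega,b_t]=-\sum_jX_j\,\partial_j\omega\,(1+\Delta_{te_j})+O(t),
\]
and the double commutators are $O(t)$. Further, $b_tv\to X\cdot\nabla v$ and $b_t^*v\to-\dv(vX)$ in $L^2$. The terms that still contain $\Delta_{te_j}$ vanish in the limit $n\to\infty$, $t\to0$, by the second condition in \eqref{eq:tight} with the norm $\|\cdot\|_+$. Taking real parts gives \eqref{eq:virial}.

In general, the contribution of $\vartheta(|k|/\rho)X$ to \eqref{eq:virial} is bounded by
\[
 C\int_{|k|<2\rho}|k|\,\|a_k\phi_n\|_+^2\dd k+C\|\omega^{-1/2}v\one_{|k|<2\rho}\| .
\]
By \eqref{eq:pull}, $\|a_k\phi_n\|_+\le C(\|a_k\phi_n\|+\|a_kr_n\|+v(k))$. So the first condition in \eqref{eq:tight} allows us to let $\rho\to0$.
\end{proof}

\section{Absence of Supersonic Stationary States}\label{sec:rigid}

Throughout this section, $\phi=\phi_n$ is a normalized tight Weyl sequence at $(P,E)$ with $E\le\cE$ and $\ip\phi{p\phi}\to u$. We omit the index $n$, and all estimates hold for large $n$. After a rotation $u=|u|e_1$, and we write $k_\perp=(0,k_2,k_3)$. We use Section~\ref{sec:dress} with $w=\min\{|u|,c\}e_1$. The excess speed and the excess energy are
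\[
 \eta=|u-w|=(|u|-c)_+,\qquad \sigma=E-w\cdot P+\tfrac12w^2-m(\infty).
\]
By \eqref{eq:cone}, $0\le\sigma\le\sigma_*$. Taking the expectation of $K(P+q)\ge m$ with $q=w-u$ gives $\eta^2\le2\sigma$.

For the next two lemmas assume $\sigma>0$. We consider the scales
\[
 \lambda\in[\lambda_0,2\lambda_0],\qquad\lambda_0=1000\,\sigma_*^{1/7}\sigma^{6/7}.
\]
Then $1000\sigma\le\lambda\le\lambda_*$, and $\lambda^{7/6}$ is comparable to $\sigma$. Let $\Pi$ be the projection that acts as $\pi(Y)$ on those soft configurations for which $|Y|\le\sqrt\lambda/8$ and every phonon has $\omega_w(k)\le4\sigma$. On all other configurations it is zero. It commutes with $K_0$, $T$ and $Y$. By Lemma~\ref{lem:scales}, $K_0\ge4\sigma$ on the range of $\Pi^\perp=1-\Pi$. Let $F=(1+\lambda^{-1/3}|Y|)^{1/2}$.

\begin{lem}\label{lem:fesh}
Let $\chi$ be any Weyl sequence at $(P,E)$ with $\|\chi\|\le1$. Then, uniformly in $\lambda$,
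\begin{gather}
 \big|\ip\chi{(K_0-\sigma)\chi}\big|\le Cg\sigma,\qquad \|F\Pi^\perp\chi\|_*\le Cg\lambda^{2/3},\label{eq:fesh}\\
 \big|\ip\chi{(p-w)\phi}-\ip{\Pi\chi}{\nabla\sfe(Y)\Pi\phi}\big|\le Cg\sqrt\sigma .\label{eq:vel}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:compare}, since $\lambda^{4/3}\le C\sigma$. By \eqref{eq:split},
\begin{equation}\label{eq:eigen}
 (K_0-\sigma'+\ph_S)\chi=r,\qquad\sigma'=E-w\cdot P+\tfrac12w^2-m_\lambda\le2\sigma,
\end{equation}
where $\|Fr\|\to0$ by Lemma~\ref{lem:number}. We take the scalar product with $F^2\Pi^\perp\chi$, first truncating $F$ at a finite height. Adding or removing a soft phonon changes $F$ by a bounded factor, because $|k|\le C\lambda^{1/3}$ on $S_\lambda$. Hence Lemma~\ref{lem:form} gives $|\ip{F^2\Pi^\perp\chi}{\ph_S\Pi^\perp\chi}|\le Cg\|F\Pi^\perp\chi\|_*^2$, and $F\le C$ on the support of $\ph_S\Pi\chi$. Since $K_0-\sigma'\ge\kappa(K_0+\lambda^{4/3})$ on the range of $\Pi^\perp$, we obtain
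\[
 \|F\Pi^\perp\chi\|_*\le C\|K_0^{-1/2}\Pi^\perp\ph_S\Pi\chi\|+o(1).
\]
Split $v\one_{S_\lambda}=v'+v''$, where $v'$ is the part with $\omega_w\le4\sigma$. It is supported in $S_{4\sigma}$, so $\|\ph(v')\Pi\chi\|\le Cg\sigma$ by \eqref{eq:field}. This vector contains no soft phonon with $\omega_w>4\sigma$, so $\sfh\ge\kappa\lambda$ on its image under $\Pi^\perp$. Its contribution is thus at most $Cg\sigma\lambda^{-1/2}\le Cg\lambda^{2/3}$. For the other part we have $a(v'')\Pi=0$ and
\[
 \|K_0^{-1/2}a^*(v'')\Pi\chi\|^2\le\sup_{|Y|\le\sqrt\lambda}\int_{S_\lambda}\frac{v(k)^2\dd k}{\omega_w(k)+\sfe(Y-k)}\le Cg^2\lambda^{4/3},
\]
by \eqref{eq:recoil}, \eqref{eq:int} and Lemma~\ref{lem:scales}(ii). This proves \eqref{eq:fesh}.

For \eqref{eq:vel}, note that $\Pi(p-w)\Pi=\nabla\sfe(Y)\Pi$. The terms containing $\Pi^\perp$ are estimated by \eqref{eq:gradh} with $\mu=\sigma$. Here we use $\|(K_0+\sigma)^{1/2}\chi\|\le C\sqrt\sigma$ and $\|(K_0+\sigma)^{1/2}\Pi^\perp\chi\|\le Cg\sqrt\sigma$, and the same bounds for $\phi$.
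\end{proof}

\begin{lem}\label{lem:dil}
For every Weyl sequence $\chi$ at $(P,E)$ with $\|\chi\|\le1$,
\begin{align}
 (1-Cg)\sigma&\le\eta\,(P_1-c+C\sqrt g),\label{eq:energy}\\
 |\ip\chi{p_\perp\phi}|&\le C\sqrt{g\sigma},\label{eq:perp}\\
 \int_{S_{\lambda_0}}|k_\perp|^2\|a_k\phi\|^2\dd k&\le Cg^{4/3}.\label{eq:few}
\end{align}
\end{lem}

\begin{proof}
Let $\sfJ$ be the identity on $\R^3$ or the projection $k\mapsto k_\perp$, and put $Z=\sfJ Y$. We first bound $Z\cdot(p-w)=Z\cdot\nabla\sfh(Y)$ from below. If $|Y|\le\sqrt\lambda/8$, then \eqref{eq:shift} gives
\[
 Z\cdot\nabla\sfh(Y)\ge\sfe(Y+Z)-\sfe(Y)-\tfrac12Z^2-\big(\sfh(Y)-\sfe(Y)\big)\ge\tfrac34Z^2-K_0\Pi^\perp .
\]
In the last step we used the bound on the Hessian, and that $\sfJ\nabla\sfe$ vanishes where $\sfJ Y=0$. For the transverse projection, the latter follows from the symmetry of $\sfe$ under rotations about $e_1$. If $|Y|>\sqrt\lambda/8$, then $\sfh\ge\kappa\lambda$, and \eqref{eq:gradh} gives
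\[
 \pm Z\cdot\nabla\sfh(Y)\le C\lambda^{-1/2}|Y|\,\sfh\le C\lambda^{-1/6}F^2K_0 .
\]
By \eqref{eq:fesh}, both errors have expectation at most $Cg^2\lambda^{7/6}\le Cg^2\sigma$. Since $P_S=P-Q_\lambda-Y$, we conclude that
\begin{equation}\label{eq:cov}
 -\ip\phi{(p-w)\cdot\sfJ P_S\,\phi}\ge\tfrac34\|\sfJ Y\Pi\phi\|^2-(u-w)\cdot\sfJ(P-Q_\lambda)-Cg^2\sigma .
\end{equation}

Now apply Lemma~\ref{lem:virial} to $X=\zeta^2\sfJ k$ with $\zeta=\vartheta(s/\lambda_0)$. The function $\zeta^2$ is an average of the functions $\one_{S_\lambda}$ over $\lambda\in[\lambda_0,2\lambda_0]$. So the integral in \eqref{eq:virial} is the corresponding average of
\begin{equation}\label{eq:sharp}
 \ip\phi{\dG(\one_{S_\lambda}\sfJ k\cdot\nabla\omega_w)\phi}-\ip\phi{(p-w)\cdot\sfJ P_S\,\phi}.
\end{equation}
We have $|\sfJ k\cdot\nabla s|\le Cs$ on $S_{\lambda_*}$, whence $|v_X|\le C\zeta v$. Lemma~\ref{lem:form} at scale $2\lambda_0$ then gives $|\ip\phi{\ph(v_X)\phi}|\le Cg\sigma$.

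Let $\sfJ=1$. Then $k\cdot\nabla\omega_w\ge\omega_w$, and \eqref{eq:fesh} yields
\[
 \ip\phi{T\phi}+\tfrac34\|Y\Pi\phi\|^2\ge\ip\phi{K_0\phi}-Cg^2\sigma\ge(1-Cg)\sigma .
\]
By \eqref{eq:cov} and Lemma~\ref{lem:scales}(iii), the quantity \eqref{eq:sharp} is therefore at least $(1-Cg)\sigma-\eta(P_1-c+C\sqrt g)$. This proves \eqref{eq:energy}.

Let $\sfJ$ be the transverse projection. Then $\sfJ(u-w)=0$, and $k_\perp\cdot\nabla\omega_w\ge\kappa|k_\perp|^2$ on $S_{\lambda_*}$. With $I=\int\zeta^2|k_\perp|^2\|a_k\phi\|^2\dd k$ we get
\[
 \kappa I+\tfrac34\inf_\lambda\|Y_\perp\Pi\phi\|^2\le|\ip\phi{\ph(v_X)\phi}|+Cg^2\sigma .
\]
In particular $\|Y_\perp\Pi\phi\|^2\le Cg\sigma$ for some $\lambda$. As $|\nabla_\perp\sfe(Y)|\le2|Y_\perp|$ on the range of $\Pi$, \eqref{eq:vel} gives \eqref{eq:perp}. Finally, splitting $v_X$ at $|k_\perp|=t$ and using Lemma~\ref{lem:number}, we find $|\ip\phi{\ph(v_X)\phi}|\le Cgt+Cgt^{-1}\sqrt I$. The choice $t=g^{1/3}$ proves \eqref{eq:few}.
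\end{proof}

\begin{cor}\label{cor:sub}
If $|u|\le c$, then $E=E(P)$ and $\ip{\phi_n}{O\phi_n}\to\langle O\rangle_u$ for all $O\in\fA$.
\end{cor}

\begin{proof}
Here $\eta=0$, so $\sigma>0$ would contradict \eqref{eq:energy}. Hence $\sigma=0$, and the claims follow from the definition of $m(\infty)$ and Lemma~\ref{lem:unique}.
\end{proof}

A markedly supersonic impurity emits more phonons than \eqref{eq:few} allows. This gives a first bound on its speed, valid for every $\cE$.

\begin{prop}\label{prop:golden}
For every $\eta_0>0$ there is $g_0>0$ such that $\eta<\eta_0$ whenever $0<g\le g_0$.
\end{prop}

\begin{proof}
Suppose $\eta\ge\eta_0$. In this proof constants may depend on $\eta_0$. We have $\sigma\ge\eta_0^2/2$ and take $\lambda=\lambda_0\ge\kappa$. By \eqref{eq:vel}, $\ip{\Pi\phi}{\partial_1\sfe\,\Pi\phi}\ge\eta_0-Cg$. Since $\partial_1\sfe$ is bounded on the range of $\Pi$, the vector $\tilde\phi=\one(\partial_1\sfe(Y)\ge\eta_0/2)\Pi\phi$ has norm at least $\kappa$. Define
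\[
 D(Y,k)=\sfe(Y-k)+\omega_w(k)-\sfe(Y),\qquad B=\{k:|k_1|\le\delta,\ \delta^2\le|k_\perp|\le2\delta^2\}.
\]
We fix $\delta>0$, independent of $g$, so small that $B\subset S_\lambda$ and that the following holds for $k\in B$ and $Y$ in the support of $\tilde\phi$:
\[
 |Y-k|\le\sqrt\lambda/4,\qquad\|\pi(Y-k)-\pi(Y)\|\le\tfrac12,\qquad -C\le\partial_{k_1}D\le-\eta_0/4 .
\]
At $k_1=0$ we have $|D|\le C\delta^2$. For small $\delta$, the function $D$ thus has a zero with $|k_1|\le\delta/2$ for each $k_\perp$. Consequently the set $\{k\in B:|D(Y,k)|\le g\}$ has measure between $\kappa g$ and $Cg$.

For $k\in B$ let $\Xi(k)=\one(|D(Y,k)|\le g)\,\pi(Y-k)\tilde\phi$. Since $\kappa g\le v\le Cg$ on $B$ and $\|\Pi^\perp\phi\|\le Cg$,
\begin{equation}\label{eq:lower}
 \re\int_Bv(k)\ip{\Xi(k)}\phi\dd k\ge\kappa g^2 .
\end{equation}
On the other hand, \eqref{eq:split} at momentum $P-k$ gives
\[
 L_k\Xi(k)=\big(D(Y,k)+\sfe(Y)+T-\sigma'+\ph_S\big)\Xi(k).
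\]
By \eqref{eq:eigen} and \eqref{eq:field}, $\|(\sfe(Y)+T-\sigma')\Pi\phi\|\le Cg$. Using \eqref{eq:field} once more, we obtain $\int_B\|L_k\Xi(k)\|^2\dd k\le Cg^3$. By \eqref{eq:pull} and \eqref{eq:few}, the left side of \eqref{eq:lower} is then at most
\[
 \int_B\|L_k\Xi(k)\|\,\|a_k\phi\|\dd k+o(1)\le Cg^{3/2}g^{2/3}=Cg^{13/6}.
\]
This is a contradiction for small $g$.
\end{proof}

The remaining excess speed may be arbitrarily small compared to $g$. We exclude it by looking at phonons whose momentum tends to zero along the Cherenkov cone.

\begin{prop}\label{prop:exact}
If $\cE=2.01c^2$ and $g>0$ is sufficiently small, then $\alpha(p_1)\le c$.
\end{prop}

\begin{proof}
Suppose $\alpha=\alpha(p_1)>c$, and let $\phi$ be extremal for $p_1$. It is tight by Proposition~\ref{prop:tight}. By rotation invariance $|u|\le\alpha$, so $u=\alpha e_1$ and $\eta=\alpha-c>0$. In particular $\sigma>0$. After a rotation about $e_1$ we may assume $P_2=0$. By Proposition~\ref{prop:golden}, $\eta$ is as small as we wish. From $\sigma\ge0$, \eqref{eq:cone} and \eqref{eq:energy} we get
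\begin{equation}\label{eq:numbers}
 P_1\le2.51c+C\sqrt g,\qquad\sigma\le1.52\,c\eta .
\end{equation}
The slope $\theta>0$ of the Cherenkov cone is defined by $c\sqrt{1+\theta^2}=\alpha$. It satisfies $c^2\theta^2\ge2c\eta$.

\emph{Step 1: the impurity cannot follow the radiation.} Let $\ell=\sqrt{3\sigma}$. By \eqref{eq:Hshift} and \eqref{eq:cone},
\[
 H_\Lambda(P-k)-\ell(p-k)_2+\tfrac12\ell^2=H_\Lambda(P-k-\ell e_2)\ge c\sqrt{P_1^2+\ell^2}-\omega(k)-\tfrac12c^2+m_c .
\]
Here $cP_1-\frac12c^2+m_c=E-\sigma+o(1)$. Moreover $c(\sqrt{P_1^2+\ell^2}-P_1)\ge\ell^2/5.04$, by \eqref{eq:numbers} and the smallness of $\ell$. Hence $\ell(p-k)_2\le L_k+1.905\,\sigma$. With \eqref{eq:numbers} this gives, for all $k$,
\begin{equation}\label{eq:chase}
 (p-k)_2\le\ell^{-1}L_k+1.1\sqrt\sigma\le\ell^{-1}L_k+0.96\,c\theta .
\end{equation}

\emph{Step 2: there are few phonons near the cone.} Let
\[
 R=\big\{q\in\R^3:|q_1-1|\le\tfrac1{100},\ |q_2-\theta|\le\tfrac\theta{100},\ |q_3|\le\tfrac\theta{100}\big\},
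\]
and let $R'$ be the concentric box of half the size. Choose $z\in C_c^\infty(R)$ with $0\le z\le1$, $z=1$ on $R'$ and $|\partial_2z|\le C/\theta$. For $0<\delta\le\ell$ we apply Lemma~\ref{lem:virial} to $X=z(k/\delta)^2e_2$. On $\delta R$ we have $\partial_2\omega\ge0.97\,c\theta$, since $\theta$ is small, and $|v_X|\le C(\delta\theta)^{-1}z(k/\delta)v$. Put
\[
 N^2=\int z(k/\delta)^2\|a_k\phi\|^2\dd k,\qquad V=\|v\one_{\delta R}\| .
\]
By \eqref{eq:pull}, $\int z(k/\delta)^2\ip{a_k\phi}{L_ka_k\phi}\dd k\le VN+o(1)$. So \eqref{eq:virial} and \eqref{eq:chase} give
\[
 \tfrac1{100}c\theta N^2\le\ell^{-1}VN+C(\delta\theta)^{-1}VN+o(1),
\]
and $N\le CV/(\delta\theta^2)$ for large $n$. In terms of $\chi_q=-\delta\,v(\delta q)^{-1}a_{\delta q}\phi$, this says
\begin{equation}\label{eq:mean}
 \frac1{|R'|}\int_{R'}\|\chi_q\|^2\dd q\le C\theta^{-4}.
\end{equation}

\emph{Step 3: the resonance.} The function $d(q)=c|q|-\alpha q_1$ vanishes on the cone $|q_\perp|=\theta q_1$, which passes through the centre of $R'$, and $|\partial_2d|\le C\theta$ on $R'$. So the set $\{q\in R':|d(q)|\le\sqrt g\,\theta^2\}$ has measure at least $\kappa\sqrt g\,|R'|$. By \eqref{eq:mean}, Lemma~\ref{lem:number} and Chebyshev's inequality, it contains points $q=q_n$ at which \eqref{eq:pull} holds for $k=\delta q$ and
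\[
 \|\chi_q\|\le Cg^{-1/4}\theta^{-2},\qquad v(\delta q)^{-1}\|a_{\delta q}r_n\|\to0 .
\]
Now let $\delta=\delta_n\to0$ so slowly that these properties persist and $\|r_n\|/\delta_n\to0$. Write $\chi=\chi_{q_n}$. Then \eqref{eq:pull} and \eqref{eq:Hshift} read
\[
 \big(H_\Lambda(P)-E+\delta(c|q|-q\cdot p)+O(\delta^2)\big)\chi=\delta\,(\phi+o(1)),
\]
where $O(\delta^2)$ is a number. In particular, $\chi$ is a Weyl sequence at $(P,E)$. Taking the scalar product with $\phi$ and dividing by $\delta$, we find
\[
 1=d(q)\ip\phi\chi-q_1\ip\phi{(p_1-\alpha)\chi}-q_\perp\cdot\ip\phi{p_\perp\chi}+o(1).
\]
The second term tends to zero by \eqref{eq:euler}. We estimate the third by \eqref{eq:perp}, using $|q_\perp|\le2\theta$ and $\sigma\le C\theta^2$. Altogether,
\[
 1\le C\sqrt g\,\theta^2\cdot g^{-1/4}\theta^{-2}=Cg^{1/4}.
\]
Since $C$ does not depend on $\theta$, this is false for small $g$.
\end{proof}

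\section{Long-Time Dynamics}\label{sec:dyn}

It remains to turn the bounds on $\alpha(A)$ into statements about the evolution. We write $\bH_\Lambda=\int^\oplus H_\Lambda(P)\dd P$ and use the corresponding norms $\|\cdot\|_\pm$.

\begin{lem}\label{lem:time}
Let $A$ and $\alpha$ be as in Section~\ref{sec:weyl}, $\cE'<\cE$ and $\eps>0$. Let $J:\R^2\to\R$ be smooth, bounded with all its derivatives, and compactly supported in the first variable. Then there is $C'$ with the following property. For all large $\Lambda$, all $\tau\ge1$ and all normalized $\Psi\in\Ran\one(\bH_\Lambda\le\cE')$, the function $\Phi_t=J(t/\tau,x_1/\tau)e^{-it\bH_\Lambda}\Psi$ satisfies
\[
 \int_\R\ip{\Phi_t}{(A-\alpha-\eps)\Phi_t}\dd t\le C'/\tau .
\]
\end{lem}

\begin{proof}
We have $\|\phi\|_+\le\|(\bH_\Lambda-E)\phi\|_-+|E+1|\|\phi\|$. Together with Lemma~\ref{lem:ineq}, this gives $M$ such that for all $E\in\R$
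\[
 \ip\phi{(A-\alpha-\eps)\phi}\le M\|(\bH_\Lambda-E)\phi\|_-^2+M(E-\cE')_+^2\|\phi\|^2 .
\]
We insert $\hat\Phi(E)=(2\pi)^{-1/2}\int e^{itE}\Phi_t\dd t$ and integrate over $E$. By Plancherel's theorem, it suffices to show that
\[
 \int\|(i\partial_t-\bH_\Lambda)\Phi_t\|_-^2\dd t\qquad\text{and}\qquad\int(E-\cE')_+^2\|\hat\Phi(E)\|^2\dd E
\]
are $O(1/\tau)$, uniformly in $\Lambda$. With $\Psi_t=e^{-it\bH_\Lambda}\Psi$ we have
\[
 (i\partial_t-\bH_\Lambda)\Phi_t=\frac i\tau\Big(\partial_1J+p_1\,\partial_2J+\frac i{2\tau}\partial_2^2J\Big)\Psi_t .
\]
For a real function $j=j(x_1)$,
\begin{equation}\label{eq:ims}
 \|j\Psi_t\|_+^2=\re\ip{j^2\Psi_t}{(\bH_\Lambda+1)\Psi_t}+\tfrac12\|j'\Psi_t\|^2 .
\end{equation}
So the first integrand is $O(\tau^{-2})$, and it is supported on an interval of length $O(\tau)$.

For the second integral write $J(s,y)=\gamma(s)\int e^{-i\mu s}J_\mu(y)\dd\mu$, where $\gamma\in C_c^\infty(\R)$ and $\|J_\mu\|_\infty$ decays rapidly in $\mu$. If $\Phi_t$ is replaced by $\gamma(t/\tau)e^{-i\mu t/\tau}\Psi_t$, the spectral theorem bounds the integral by a constant times $(1+\mu^2)/\tau$. Minkowski's inequality finishes the proof.
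\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{thm:main} and~\ref{thm:high}}]
For Theorem~\ref{thm:main} let $\cE_0=2c^2$ and $\cE=2.01c^2$. Then $\alpha(p_1)\le c$ by Proposition~\ref{prop:exact}. For Theorem~\ref{thm:high} let $\cE=\cE_0+1$. Then $\alpha(p_1)<c'$ for small $g$, by Propositions~\ref{prop:tight} and~\ref{prop:golden}. Fix $\cE'\in(\cE_0,\cE)$. By Proposition~\ref{prop:ren}, $\bH_\Lambda\to\bH$ in the strong resolvent sense. So the unitary groups converge strongly, and $\one(\bH_\Lambda\le\cE')\Psi\to\Psi$ for $\Psi\in\Ran\one(\bH\le\cE_0)$. Estimates on bounded observables that are uniform in $\Lambda$ thus carry over to $\bH$.

\emph{The speed bound.} Let $\alpha=\alpha(p_1)$ and choose $\eps>0$ with $\alpha+3\eps<c'$. Take a real $j\in C_c^\infty((\eps,2\eps))$ with $\int j^2=1$, and put $f(y)=\int_{-\infty}^yj^2$. For $\Psi_t$ as in Lemma~\ref{lem:time}, let
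\[
 G(t)=\ip{\Psi_t}{f(y_t)\Psi_t},\qquad y_t=\big(x_1-(\alpha+\eps)t\big)/\tau .
\]
Then $G'(t)=\tau^{-1}\ip{j(y_t)\Psi_t}{(p_1-\alpha-\eps)j(y_t)\Psi_t}$, and $|G'|\le C_0/\tau$ by \eqref{eq:ims}. Let $0\le\gamma\le1$ be smooth, equal to one on $[0,1]$ and supported in $[-\beta,1+\beta]$. Lemma~\ref{lem:time} with $J(s,y)=\gamma(s)j(y-(\alpha+\eps)s)$ gives $G(\tau)\le G(0)+2C_0\beta+C'\tau^{-2}$. Therefore
\[
 \|\one(x_1\ge(\alpha+3\eps)\tau)\Psi_\tau\|^2\le\|\one(x_1\ge\eps\tau)\Psi\|^2+2C_0\beta+C'\tau^{-2}.
\]
We let $\Lambda\to\infty$, then $\tau\to\infty$, and then $\beta\to0$. By rotation invariance, the same conclusion holds in every direction. Finitely many half-spaces $\{e\cdot x\ge\alpha+3\eps\}$ with $|e|=1$ cover $\{|x|\ge c'\}$. This proves Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:high}.

\emph{Relaxation.} Let $\cE=2.01c^2$. By rotation invariance and Proposition~\ref{prop:exact}, every normalized Weyl sequence with $E\le\cE$ has $|u|\le c$. Let $O\in\fA$ be selfadjoint. An extremal sequence for $O$ is tight, so Corollary~\ref{cor:sub} gives $\alpha(O)\le\max_{|w|\le c}\langle O\rangle_w$. Lemma~\ref{lem:time} with $J(s,y)=\gamma(s)$ and the same limits as above, followed by $\eps\to0$, yield
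\[
 \limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\ip{\Psi_t}{O\Psi_t}\dd t\le\max_{|w|\le c}\langle O\rangle_w .
\]
By Proposition~\ref{prop:polaron}, the states $\int\langle\,\cdot\,\rangle_w\dd\nu(w)$ form a convex, weak-$*$ compact set. A limit point outside this set could be separated from it by a selfadjoint $O\in\fA$, contrary to the last inequality. This proves (ii).

\emph{Eigenvalues.} Let $\psi$ be a normalized eigenvector of $H(P)$ with eigenvalue $E\le2c^2$. As in \eqref{eq:approx}, there is a normalized Weyl sequence at $(P,E)$ that converges to $\psi$. By Lemma~\ref{lem:number} and interpolation, it converges in the form norm of $\dG(\omega\one_B)$ for each bounded $B$. Hence it is tight. Its velocity satisfies $|u|\le c$, so $E=E(P)$ by Corollary~\ref{cor:sub}. This proves (iii).
\end{proof}

We finally justify the statement on the energy distribution in Remark~\ref{rem:quench}. Fix $P$, take $w=0$ and fix a large $\lambda$. Then $0\le m_\lambda\le Cg\lambda$ by \eqref{eq:field}. By Lemma~\ref{lem:scales}, $h_\lambda(P)$ has a normalized ground state $\psi$ with $\|\psi-\Omega\|\le C(g+|P|\lambda^{-1/2})$ and
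\[
 \|(H_\Lambda(P)-\tfrac12P^2)\psi\|\le C(g\lambda+g^{2/3}P^2).
\]
Let $\Lambda\to\infty$, then $g\to0$, and then $\lambda\to\infty$. It follows that the spectral measure of $H(P)$ in the state $\Omega$ converges weakly to the point mass at $\frac12P^2$ as $g\to0$.

\end{document}
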